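\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\def\Sig{\Sigma}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Mod{\operatorname{Mod}}
\def\SW{\operatorname{SW}}
\def\dfn#1{{\em #1}}

\title[Exotic Stein fillings]{Exotic Stein fillings of all \\ sufficiently twisted open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every contact 3--manifold supported by an open book with connected binding, genus at least two and fractional Dehn twist coefficient greater than three has infinitely many homeomorphic but pairwise non-diffeomorphic simply connected Stein fillings. Infinitely many simply connected Stein fillings exist as soon as the coefficient is greater than one, and this second bound is sharp.
\end{abstract}

\maketitle

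\section{Introduction}

A \dfn{Stein filling} of a contact 3--manifold is a compact Stein domain having that contact manifold as its boundary. We call a family of fillings \dfn{exotic} if its members are homeomorphic but pairwise non-diffeomorphic. The first infinite exotic families of simply connected Stein fillings were found by Akhmedov, Etnyre, Mark and Smith \cite{AEMS}. Their contact manifolds are supported by open books whose page has genus $g>4$ and one boundary component $\delta$, and whose monodromy is a power $t_\delta^{2m}$ of the right-handed boundary twist. Such families have since been found for other singularity links \cite{AO}, with $b_2=2$ \cite{AY, Yasui}, and very recently with contractible fillings \cite{AAPY}. There are also contact manifolds with arbitrarily large Stein fillings \cite{BV, DKP, BMV}, and planar ones with infinitely many \cite{Baykur}. In these works the contact manifolds are special ones, constructed together with their fillings. Our main result is that the conclusion of \cite{AEMS} holds for \emph{every} monodromy that twists enough about the boundary.

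Throughout, $\Sig$ is a compact oriented surface of genus $g\geq 2$ with connected boundary $\delta$. For $\phi$ in the mapping class group $\Mod(\Sig)$ we write $(M_\phi,\xi_\phi)$ for the contact manifold supported by the open book $(\Sig,\phi)$, and $c(\phi)$ for the fractional Dehn twist coefficient of Honda, Kazez and Mati\'c \cite{HKM1}.

\begin{thm}\label{thm:main}
If $c(\phi)>3$, then $(M_\phi,\xi_\phi)$ has an infinite exotic family of simply connected Stein fillings. It has such families in infinitely many homeomorphism types.
\end{thm}

Since $c(t_\delta^k)=k$, this includes the contact manifolds of \cite{AEMS} with $m\geq2$, now in every genus $g\geq 2$. It applies equally to pseudo-Anosov monodromies. For instance, a fibered knot in $S^3$ has $|c|\leq 1/2$ \cite{KR}, so the theorem applies to $-1/n$ surgery on any fibered knot of genus at least two, for every $n\geq 4$.

Notice that we do not assume $\xi_\phi$ is Stein fillable. For pseudo-Anosov $\phi$ the inequality $c(\phi)\geq1$ implies weak fillability \cite{HKM2}, but to our knowledge no lower bound on $c(\phi)$ was known to imply Stein fillability. The first step of the proof finds the optimal such bound.

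\begin{thm}\label{thm:sharp}
If $c(\phi)>1$, then $\phi$ is a product of right-handed Dehn twists, and $(M_\phi,\xi_\phi)$ has simply connected Stein fillings of arbitrarily large Euler characteristic. In each genus $g\geq 2$ there are monodromies with $c(\phi)=1$ for which $(M_\phi,\xi_\phi)$ has no Stein filling.
\end{thm}

Thus unbounded Euler characteristics, whose existence was asked about in \cite{AEMS} and first established in \cite{BV}, occur for all monodromies with $c(\phi)>1$. In genus one no bound on $c(\phi)$ forces a positive factorization, because the mapping class group has infinite cyclic abelianization. We do not know whether the constant $3$ in Theorem~\ref{thm:main} can be lowered to $1$. By Theorem~\ref{thm:sharp} it cannot be lowered further.

The proof of Theorem~\ref{thm:sharp} uses two known ideas: the monotone sequences of arcs of \cite{HKM1}, and the long factorizations of Dalyan, Korkmaz and Pamuk \cite{DKP}. The new point is that all the left-handed twists in a monodromy can be collected on a single curve. For Theorem~\ref{thm:main} we find, inside a filling, a punctured torus bounded by the binding, and we sum with part of a K3 surface along it using infinitely many framings. As in \cite{AY, Yasui}, the results are distinguished by the genera of embedded surfaces.

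\section{Positive Dehn twists and arcs}

\subsection{Comparing mapping classes}
Call an element of $\Mod(\Sig)$ \dfn{positive} if it is a product, possibly empty, of right-handed Dehn twists about non-separating curves. Write $f\geq h$ if $fh^{-1}$ is positive. The positive elements form a conjugation invariant monoid. So these inequalities can be multiplied together, and deleting letters from a positive word makes it smaller. We use the braid and chain relations freely, see \cite{FM}.

If $a$ is a non-separating properly embedded arc, let $\Sig_a$ be $\Sig$ cut along $a$. This surface has genus $g-1$ and two boundary components, and we regard $\Mod(\Sig_a)$ as the stabilizer of $a$ in $\Mod(\Sig)$.

\begin{lem}\label{lem:cofinal}
Let $d$ and $e$ be the boundary curves of $\Sig_a$. Then $t_dt_e\geq t_x^2$ for every curve $x$ that is non-separating in $\Sig_a$. For each $f\in\Mod(\Sig_a)$ the element $f(t_dt_e)^N$ is positive for all large $N$.
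\end{lem}
\begin{proof}
Extend $x$ to a chain of $2g-1$ curves in $\Sig_a$. The chain relation writes $t_dt_e$ as a positive word in which $t_x$ occurs $2g$ times. The second claim follows, since $t_dt_e$ is central in $\Mod(\Sig_a)$ and this group is generated by $t_d$, $t_e$ and twists $t_x$ as above.
\end{proof}

The next lemma is a variant of the construction in \cite{DKP}, see also \cite{BMV}.

\begin{lem}\label{lem:reserve}
If the curves $b$ and $e$ meet transversely in one point, then $t_\delta t_b\geq t_e^N$ for every $N$.
\end{lem}
\begin{proof}
Let $c_1,\dots,c_{2g}$ be a chain in $\Sig$, with twists $t_i$, and let $y,z$ be the boundary curves of a neighborhood of $c_1\cup c_2\cup c_3$. Put
\[
D=(t_1t_2t_3)^4=t_yt_z,\qquad h=t_4t_3t_2t_1^2t_2t_3t_4,\qquad s=t_4t_yt_3t_4 .
\]
The element $h$ commutes with $t_1,t_2,t_3$, and $hD=(t_1t_2t_3t_4)^5$ acts as the hyperelliptic involution near $c_1\cup\dots\cup c_4$. Hence $h(c_3)=c_3$ and $h(y)=z$. Since $y,c_4,c_3$ is a chain, $s$ exchanges $y$ and $c_3$. So the positive element $u=hs$ takes $y$ to $c_3$ and $c_3$ to $z$. With $w=t_y^Nt_3^{-N}$ and $N\geq 0$ we get
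\[
1\leq w^{-1}uw=w^{-1}(uwu^{-1})u=D^{-N}t_3^{2N}u .
\]
As $D\geq t_3^4$, it follows that $u\geq t_3^{2N}$ for all $N$. Finally $t_\delta=(t_1\cdots t_{2g})^{4g+2}\geq h^2D^2$, and so
\[
t_{h(c_4)}t_\delta\ \geq\ h\,t_4\,D^2\,h\ \geq\ h\,t_4\,t_y\,t_3t_4=u .
\]
This proves the lemma for $b=h(c_4)$ and $e=c_3$. These curves meet once, and all such pairs are equivalent under $\Mod(\Sig)$.
\end{proof}

\subsection{Arcs and lassos}
Fix an interval $B\subset\partial\Sig$. Left and right are as seen by someone entering $\Sig$ through $B$. From now on an \dfn{arc} is an oriented, properly embedded arc that starts in $B$ and is not boundary parallel, taken up to isotopy through such arcs. Lift an arc to the universal cover so that it starts on a fixed lift of $B$. The arc is determined by the boundary line on which this lift ends. Ordering these lines from left to right gives a total order on arcs, invariant under $\Mod(\Sig)$. If $a$ and $a'$ are disjoint and $a$ starts to the left of $a'$, then $a\leq a'$, with equality only if they are parallel.

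A \dfn{lasso} is an unoriented, non-separating, properly embedded arc with both ends in $B$, up to isotopy keeping the ends in $B$. A lasso $\ell$ determines arcs $\ell^-\leq\ell^+$, starting at its left and right ends. A neighborhood of $\ell\cup\delta$ is a pair of pants. Its boundary curve isotopic to the union of $\ell$ and a subinterval of $B$ is the \dfn{inner curve} of $\ell$, and the remaining one other than $\delta$ is the \dfn{outer curve}. These are the boundary curves of $\Sig_\ell$.

Write $\ell\to\ell'$ if some positive element takes $\ell$ to $\ell'$. This relation is transitive and invariant under $\Mod(\Sig)$.

\begin{lem}\label{lem:link}
Suppose $\ell$ and $\ell'$ are disjoint lassos whose ends alternate along $B$, the leftmost end belonging to $\ell$. Then $\ell'=t_b(\ell)$ for a curve $b$ meeting $\ell$ once.
\end{lem}
\begin{proof}
Orient both lassos from their left ends. Let $b$ run along $\ell'$, return along the left side of $\ell$, and close up by crossing $\ell$ near its initial point. Then $t_b(\ell)$ turns right onto $b$, so it is homotopic to the path $\ell'\ell^{-1}\ell$.
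\end{proof}

Given an arc $a$, let $L^-(a)$ be the set of lassos that can be drawn disjoint from $a$ with both ends immediately to the left of the initial point of $a$. In particular the terminal point of $a$ is not to lie between any two of these three points. Define $L^+(a)$ in the same way on the right. Note that $\ell\in L^-(\ell^+)\cap L^+(\ell^-)$.

\begin{lem}\label{lem:cross}
If $\ell\in L^-(a)$ and $\ell'\in L^+(a)$, then $\ell\to\ell'$.
\end{lem}
\begin{proof}
Isotope $a$ so that it ends outside $B$. It then cuts $B$ into a left part $B_-$, containing the ends of $\ell$, and a right part $B_+$, containing those of $\ell'$. Let $I\subset B_-$ and $I'\subset B_+$ be the intervals between the ends of $\ell$ and of $\ell'$.

If $a$ separates $\Sig$, then $\ell$ and $\ell'$ lie on different sides of it, and their union does not separate $\Sig$. Choose a lasso $\gamma$ from $I$ to $I'$ that misses both. Then $\ell\to\gamma\to\ell'$ by Lemma~\ref{lem:link}.

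Suppose $a$ does not separate. Then $B_-$ and $B_+$ lie on different boundary components of $\Sig_a$. Let $t_-$ and $t_+$ be the twists about these components. The component of $\Sig_a\setminus\ell$ containing $I$ also contains $B_+$, for otherwise $\ell$ would separate $\Sig$. So there is a lasso $\gamma\subset\Sig_a$ from $I$ to $B_+$ that misses $\ell$. Likewise there is a lasso $\gamma'\subset\Sig_a$ from $B_-$ to $I'$ that misses $\ell'$. By Lemma~\ref{lem:link}, $\ell\to\gamma$ and $\gamma'\to\ell'$.

Both $\gamma$ and $\gamma'$ join the two boundary components of $\Sig_a$, so $f(\gamma)=\gamma'$ for some $f\in\Mod(\Sig_a)$. Hence $f(\ell)\to\ell'$. Choose $N$ so that $f(t_-t_+)^N$ is positive. Since $t_+$ fixes $\ell$ and $t_-$ fixes $\ell'$,
\[
\ell\ \to\ f(t_-t_+)^N(\ell)=t_-^Nf(\ell)\ \to\ t_-^N(\ell')=\ell' . \qedhere
\]
\end{proof}

\begin{lem}\label{lem:chain}
If $a<a'$ are arcs, there is a lasso $m$ with $a\leq m^-\leq m^+\leq a'$. If $\ell$ and $\ell'$ are lassos with $\ell^+\leq(\ell')^-$, then $\ell\to\ell'$.
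\end{lem}
\begin{proof}
Given $a<a'$, we will find arcs $a=a_0,a_1,\dots,a_r=a'$ and lassos $m_i\in L^+(a_{i-1})\cap L^-(a_i)$. Then $a_{i-1}\leq m_i^-\leq m_i^+\leq a_i$, which gives the first claim. Taking $a=\ell^+$ and $a'=(\ell')^-$, Lemma~\ref{lem:cross} gives $\ell\to m_1\to\dots\to m_r\to\ell'$. If $\ell^+=(\ell')^-$, that lemma applies directly.

We first join $a$ to $a'$ by a non-decreasing sequence in which consecutive arcs are disjoint, following \cite{HKM1}. Give $\Sig$ a hyperbolic metric with geodesic boundary, and represent $a$ and $a'$ by geodesics with the same initial point. If their interiors meet, let $\gamma$ follow $a'$ until it first hits $a$, turn left, and follow $a$ to the boundary. The lift of $\gamma$ ends by running along a lift of $a$ that crosses the chosen lift of $a'$ once and misses the chosen lift of $a$. So it ends between the two chosen lifts. Thus $\gamma$ is not boundary parallel and $a\leq\gamma\leq a'$. Separate the initial points slightly and push $\gamma$ off to its left. It is then embedded, misses $a$, and meets $a'$ fewer times than $a$ does. The sequence exists by induction.

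So we may assume that $a$ and $a'$ are disjoint, with $a$ starting on the left. Their endpoints cut the part of $B$ between their initial points into at most three intervals. Consider one such interval $J$. Let $b$ and $b'$ be the arcs starting at its left and right ends, each of which is $a$ or $a'$ with some orientation. Let $U$ be the component of $\Sig$ cut along $a\cup a'$ that contains $J$.

Suppose $U$ is a disk. If it met both sides of one of the arcs, then either $\partial \Sig$ would be disconnected or $g=1$. So $U$ is a rectangle, $b=b'$, and we can skip $J$. If $U$ is not a disk, it contains a curve that is non-separating in $\Sig$, because $H_1(U)\to H_1(\Sig)$ is injective. Joining this curve to $J$ by a band in $U$ gives a lasso in $L^+(b)\cap L^-(b')$.
\end{proof}

\section{Positive factorizations}

Call $\psi\in\Mod(\Sig)$ \dfn{advancing} if $\psi(a)>a$ for at least one arc $a$. We need only the following standard properties of the fractional Dehn twist coefficient \cite{HKM1, KR}: we have $c(t_\delta\psi)=c(\psi)+1$; if $\psi$ fixes an arc then $c(\psi)=0$; and if $c(\psi)>0$ then $\psi$ is advancing.

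Say that a lasso $\ell$ is \dfn{inside} a lasso $m$ if it is disjoint from $m$ and its ends lie between those of $m$. Then $m^-\leq\ell^-\leq\ell^+\leq m^+$. A parallel copy of $m$ is allowed here.

\begin{lem}\label{lem:inside}
If $\psi$ is advancing, there is a lasso $m$ with $m^+\leq\psi(m^-)$. For any such $m$ and any lassos $\ell,\ell'$ inside $m$ we have $\ell'\to\psi(\ell)$.
\end{lem}
\begin{proof}
If $a<\psi(a)$, Lemma~\ref{lem:chain} gives $m$ with $a\leq m^-\leq m^+\leq\psi(a)\leq\psi(m^-)$. For the second claim, $(\ell')^+\leq m^+\leq\psi(m^-)\leq\psi(\ell)^-$, and Lemma~\ref{lem:chain} applies again.
\end{proof}

\begin{lem}\label{lem:positive}
If $\psi$ is advancing, then $t_\delta\psi$ is positive. It has arbitrarily long positive factorizations whose curves normally generate $\pi_1(\Sig)$.
\end{lem}
\begin{proof}
Take $m$ as in Lemma~\ref{lem:inside}. Since $\Sig_m$ has positive genus, we can choose a lasso $\ell$ inside $m$ and a curve $b\subset\Sig_m$ meeting $\ell$ once. Let $d$ and $e$ be the inner and outer curves of $\ell$. The ends of $\ell$ cut a boundary component $C$ of $\Sig_m$ into two intervals. Closing up $\ell$ with one of them gives $d$. Let $x$ be the curve obtained from the other.

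The curve $b$ meets each of $d$, $e$ and $x$ once. In particular $d$ and $x$ are non-separating in $\Sig_m$, so $p(d)=x$ for some $p\in\Mod(\Sig_m)$. Multiplying by boundary twists of $\Sig_m$, we may assume by Lemma~\ref{lem:cofinal} that $p$ is positive. The classes $[d]$ and $[C]$ are independent in $H_1(\Sig)$ and $[x]=\pm[d]\pm[C]$. So $x$ is also non-separating in $\Sig_\ell$.

The lasso $t_bp(\ell)$ is inside $m$, so $\psi(\ell)=Pt_bp(\ell)$ for some positive $P$. Thus $\psi=Pt_bp\,\sigma$ with $\sigma\in\Mod(\Sig_\ell)$. Applying both parts of Lemma~\ref{lem:cofinal} to $\Sig_\ell$, we find for large $N$ that
\begin{align*}
\psi\ &\geq\ t_b\,p\,(t_dt_e)^{-N}=t_b\,p\,t_d^{-2N}(t_dt_e)^N\,t_e^{-2N}\\
&\geq\ t_b\,\bigl(p\,t_d^{-2N}t_x^{2N}\bigr)\,t_e^{-2N}
= t_b\,\bigl(t_x^{-2N}p\,t_x^{2N}\bigr)\,t_e^{-2N}\ \geq\ t_b\,t_e^{-2N}.
\end{align*}
By Lemma~\ref{lem:reserve}, $t_\delta\psi$ is positive.

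For the second claim, choose a lasso $m'$ disjoint from $m$ whose left end lies between the ends of $m$ and whose right end lies to their right. By Lemma~\ref{lem:link}, $m'=t_{b'}(m)$ for a curve $b'$ meeting $m$ once. For any $f\in\Mod(\Sig_m)$ we have
\[
t_{b'}f(m^-)=(m')^-<m^+\leq\psi(m^-).
\]
So $(t_{b'}f)^{-1}\psi$ is advancing, and by what we have just proved $t_\delta\psi\geq t_{b'}f$. Take $f$ to be an arbitrarily long positive word involving all the curves of a chain of length $2g-1$ in $\Sig_m$. These curves and $b'$ normally generate $\pi_1(\Sig)$.
\end{proof}

\section{Punctured tori bounded by the binding}

We now split off a factor of the monodromy whose binding has a Seifert surface of genus one.

\begin{lem}\label{lem:split}
If $c(\phi)>3$, then $\phi=P\,t_\delta^2\,\phi_1$, where $P$ is positive, $t_\delta^{-1}\phi_1$ is advancing, and $\phi_1$ has the following property. There is a pair of pants $Q\subset\Sig$, bounded by $\delta$ and non-separating curves $d$ and $e$, such that $\phi_1(e)=d$ and $\phi_1$ takes the side of $e$ facing away from $Q$ to the side of $d$ facing $Q$.
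\end{lem}
\begin{proof}
The class $\psi=t_\delta^{-3}\phi$ is advancing. Take $m$ as in Lemma~\ref{lem:inside}, with inner curve $d$ and outer curve $e$, and let $Q$ be the pair of pants around $m\cup\delta$. Choose an embedded path that starts between the ends of $m$, leaves $Q$ across $d$, and runs outside $Q$ to a point of $e$. Let $\ell$ be the lasso that follows this path, goes around a parallel copy of $e$, and returns. Then $\ell$ is inside $m$, is not parallel to $m$, and has inner curve $e$.

By Lemma~\ref{lem:inside} we have $m\to\psi(\ell)$. So $\psi=P\psi_1$ with $P$ positive and $\psi_1(\ell)=m$. Since $\ell^+<m^+$, the class $\psi_1$ is advancing. It takes the inner curve of $\ell$ to that of $m$, and the side facing $\ell$ to the side facing $m$. Set $\phi_1=t_\delta\psi_1$.
\end{proof}

Let $N=\Sig\times[0,1]/(y,1)\sim(\phi_1(y),0)$ be the exterior of the binding in $M_{\phi_1}$.

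\begin{lem}\label{lem:torus}
There are a contact form $\alpha$ adapted to the open book $(\Sig,\phi_1)$ and a properly embedded once-punctured torus $R\subset N$ such that $R$ agrees with a page near $\partial N$ and $d\alpha>0$ on $R$.
\end{lem}
\begin{proof}
Let $R=(Q\times\{0\})\cup(e\times[0,1])$. The annulus joins the boundary curves $e$ and $d$ of $Q$, and the condition on sides says that $R$ is orientable. So $R$ is a once-punctured torus, which we orient by $Q$.

Let $\lambda$ be a Liouville form on $\Sig$. On $N$ we use the Thurston--Winkelnkemper form
\[
\alpha=(1-\beta(\theta))\lambda+\beta(\theta)\phi_1^*\lambda+K\,d\theta,
\]
where $K$ is large and $\beta$ rises monotonically from $0$ to $1$ and is constant near the ends of $[0,1]$. Stokes' theorem gives $\int_Rd\alpha=\int_\Sig d\lambda>\int_Qd\lambda$, so $d\alpha$ has positive integral over the annulus. There $d\alpha=\beta'd\theta\wedge(\phi_1^*\lambda-\lambda)$. In particular $\phi_1^*\lambda-\lambda$ has non-zero integral over $e$. After adding to $\lambda$ an exact form supported near $e$, we may assume that it is nowhere zero on $e$. Then $d\alpha\geq0$ on $R$. This persists when the corners of $R$ are rounded, since $d\alpha=d\lambda$ near them.

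Choose an area form on $R$ that equals $d\alpha$ near $\partial R$ and has the same integral. It can be written as $d\alpha+d\zeta$ with $\zeta$ supported in the interior of $R$. Extend $\zeta$ to a form supported in the interior of $N$, and add a small multiple of it to $\alpha$. The new form is still adapted to the open book, and its differential is positive on $R$.
\end{proof}

In the language of Avdek \cite{Avdek}, $R$ is a Liouville hypersurface in $M_{\phi_1}$. Given a copy of $R$ as a Liouville hypersurface in a second contact manifold $G$, the \dfn{Liouville connect sum} is formed by removing standard neighborhoods of the two copies and identifying the resulting convex boundaries. It is shown in \cite{Avdek} that attaching $R\times[0,1]\times[0,1]$ along these two neighborhoods gives a Weinstein cobordism from $M_{\phi_1}\sqcup G$ to the Liouville connect sum. We take $G$ to be the contact manifold supported by the open book $(R,t_{\partial R}^2)$, and the second copy of $R$ to be a page.

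\begin{lem}\label{lem:sum}
This Liouville connect sum is supported by the open book $(\Sig,t_\delta^2\phi_1)$.
\end{lem}
\begin{proof}
The complement of a standard neighborhood of a page of $G$ is again such a neighborhood. So the sum is obtained by cutting $M_{\phi_1}$ along $R$ and regluing by $t_{\partial R}^2$. We support this twist in a collar $A$ of $\partial R$ that lies in a page of $N$, where it becomes $t_\delta^2$.

It remains to check that the contact structure is the supported one. Use the Reeb flow to identify a neighborhood of $R$ with $(R\times I,\,dz+\lambda_R)$, where $\lambda_R=\alpha|_R$. Adding to $\alpha$ a non-negative bump function of $z$ times $dz$, we can make $I$ as long as we like. This does not change $d\alpha$ on $N$, and near $\partial N$ it only rescales and reparametrizes $\theta$. So the form still extends to one adapted to the open book. Represent the twist by a map $f$ supported in $A$ with $f^*\lambda_R=\lambda_R+dh$, where $h=0$ near $\partial R$. The regluing is then by the map $(y,z)\mapsto(f(y),z-h(y))$, which preserves the contact form. Over $R\setminus A$ this only changes the lengths of Reeb trajectories, and over $A$ it composes the return map of the pages with $f$. Thus the new Reeb field is transverse to the pages of $(\Sig,t_\delta^2\phi_1)$, and nothing has changed near the binding.
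\end{proof}

\section{Stein fillings}

A positive factorization of $\phi$ of length $n$ defines a Lefschetz fibration over the disk with fiber $\Sig$, whose total space is a Stein filling of $(M_\phi,\xi_\phi)$. It has Euler characteristic $1-2g+n$, and its fundamental group is $\pi_1(\Sig)$ modulo the vanishing cycles. In the same way a positive element $P$ gives a Weinstein cobordism from $M_\phi$ to $M_{P\phi}$. See \cite{AkO1, LP}. Recall also that a Weinstein domain carries a Stein structure with the same contact boundary \cite{CE}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
If $c(\phi)>1$ then $t_\delta^{-1}\phi$ is advancing, and Lemma~\ref{lem:positive} gives the first statement.

For the second, let $d$ and $e$ be non-separating curves that bound a pair of pants $Q$ with $\delta$, and let $\eta_k=t_\delta(t_dt_e)^{-k}$. Since $t_dt_e$ fixes an arc in $Q$, we have $c(\eta_k)=1$. The manifold $M_{\eta_0}$ is the Boothby--Wang circle bundle of Euler number $-1$, so the disk bundle of Euler number $+1$ is a concave symplectic cap for it. Adding the six Weinstein handles that lead from $M_{\eta_3}$ to $M_{\eta_0}$ gives a concave cap for $M_{\eta_3}$.

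This cap contains a linear chain of spheres of squares $-2,-2,-1,-2,-2$. The middle one consists of $Q$, the cores of two handles and a fiber of the disk bundle. The others come from the parallel copies of $d$ and $e$. Blowing down the third, second and first spheres in turn, we see that the cap contains a smoothly embedded sphere of square $+1$. Li, Mak and Yasui \cite{LMY} show that the Stein fillings of a contact manifold with such a cap (an adjunction cap, in their terminology) have bounded Betti numbers. But a Stein filling of $M_{\eta_k}$, $k\geq 3$, extends to one of $M_{\eta_3}$ by attaching $2k-6$ handles along copies of $d$ and $e$, and the result has $b_2\geq 2k-8$. So $M_{\eta_k}$ has no Stein filling when $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\phi=Pt_\delta^2\phi_1$ as in Lemma~\ref{lem:split}, and let $N$, $R$ and $G$ be as in the previous section.

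\smallskip\noindent{\em The fillings.}
By Lemma~\ref{lem:positive} there is a simply connected Lefschetz fibration $W$ filling $M_{\phi_1}$, and we may take $\chi(W)$ as large as we like. Let $E$ be the complement of a neighborhood of a regular fiber $F$ and a section in the elliptic K3 surface $E(2)$. It is a Lefschetz fibration with fiber $R$ and monodromy $t_{\partial R}^2$, and so a simply connected Stein filling of $G$.

Away from the collar $A$, the mapping torus in $G$ is $(R\setminus A)\times S^1$ with a contact form $\lambda_R+K\,d\theta$. Represent a class $u\in H^1(R,\partial R;\Z)\cong\Z^2$ by a map $u\colon R\to S^1$ that vanishes near $A$, and define a diffeomorphism of $G$ by
\[
g_u(y,\theta)=(y,\theta+u(y)).
\]
The forms $\lambda_R+K\,d\theta+sK\,du$, $0\leq s\leq 1$, are all contact. By Gray's theorem $g_u$ is isotopic to a contactomorphism. Fill the two lower ends of the cobordism of Lemma~\ref{lem:sum} with $W$ and $E$, attaching $E$ by this contactomorphism, and add the cobordism given by $P$ on top. The result is a Stein filling $W_u$ of $(M_\phi,\xi_\phi)$.

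\smallskip\noindent{\em Their topology.}
Let $V$ be the Lefschetz fibration with monodromy $P\phi_1$ obtained from $W$ by adding a collar $N\times[0,1]$ and the handles of $P$. It is simply connected, and $R\subset N$ is properly embedded in it. In $W_u$ the piece $E$ has been inserted between $W$ and this collar, along a neighborhood of $R$. So, smoothly,
\begin{equation}\label{eq:W}
W_u=\bigl(V\setminus (R\times D^2)\bigr)\cup_{R\times S^1}E ,
\end{equation}
where the gluing map differs from that of $W_0$ by $g_u$. The fundamental group of the first piece is normally generated by the meridian $\mu$ of $R$. Hence $W_u$ is simply connected.

Let $L\cong\Z^2$ be the subgroup of $H_2(R\times S^1)$ consisting of the classes $y\times\mu$ with $y\in H_1(R)$. We claim that each non-zero $\rho=y\times\mu$ in $L$ has non-zero intersection with some class in $H_2(W_u)$. Choose $y'\in H_1(R)$ with $y\cdot y'\neq0$. For a suitable integer $j$, the cycle $y'+j\mu$ in $R\times S^1$ bounds in the first piece of \eqref{eq:W}. It also bounds in $E$. The two bounding chains form the required class. Since $\rho^2=0$, it follows that $H_2(W_u)$ contains classes of positive square, and such classes then span it rationally.

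\smallskip\noindent{\em Closed manifolds.}
Extend the factorization of $P\phi_1$ to a positive factorization of a power of $t_\delta$. This embeds $V$ in a closed, simply connected Lefschetz fibration $X$ over $S^2$, in the complement of a section $S$. We may arrange that $b^+(X)>1$, see \cite{AkO2}. The manifold $X$ is symplectic \cite{GS}, so its Seiberg--Witten invariant $\SW_X\in\Z[H_2(X)]$ is non-zero \cite{Taubes1}. A normal disk to $S$ caps off $R$ to a torus $T\subset X$ of square zero that meets $S$ once. By \eqref{eq:W}, $W_u$ embeds in the fiber sum
\[
X_u=X'\cup_{T^3}\bigl(E(2)\setminus\nu F\bigr),\qquad X'=X\setminus\nu T .
\]
Let $F_u\in H_2(\partial X')$ be the class to which the fiber $F$ is glued. From the formula for $g_u$ we see that $u\mapsto F_u-F_0$ is an isomorphism onto $L$. By Mayer--Vietoris, the kernel of $H_2(X')\to H_2(X)$ is the image of $L$. Also $H_2(X')\to H_2(X_u)$ is injective, because $E(2)\setminus\nu F$ is simply connected.

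We use Taubes' product formula \cite{Taubes2}. Suppose a closed 4--manifold with $b^+>1$ is split along a 3--torus on which some class $\varpi\in H^2(\,\cdot\,;\R)$ is non-zero. Then up to sign its Seiberg--Witten invariant is the product of the images of the relative invariants of the two pieces. These are formal sums of second homology classes, depending only on the piece and the restriction of $\varpi$. The relative invariant of $T\times D^2$ is $(e^T-e^{-T})^{-1}$, and that of $E(n)\setminus\nu F$ is $(e^F-e^{-F})^{n-1}$. In all our splittings we take $\varpi$ to be dual to the section $S$ on $X'$.

Let $\Delta$ be the relative invariant of $X'$. Gluing $X'$ to $E(1)\setminus\nu F$ shows that $\Delta$ is a finite sum. We have
\begin{equation}\label{eq:SW}
\SW_{X_u}=\pm\Delta\cdot(e^{F_u}-e^{-F_u}),
\end{equation}
and the image of $\Delta$ in $\Z[H_2(X)]$ is $\pm\SW_X\cdot(e^T-e^{-T})$. This last element is non-zero, so two of its terms differ by $nT$ for some $n\geq1$. Therefore two terms of $\Delta$ differ by $nF_0+q\rho$, where $q\in\Z$ and $\rho$ is a non-zero element of $L$. None of $n$, $q$, $\rho$ depends on $u$.

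\smallskip\noindent{\em Distinguishing the fillings.}
For each integer $k$ choose $u=u(k)$ with $F_u=F_0+k\rho$. Given $v\in H_2(X_u)$, let $w(v)$ be the difference between the largest and smallest values of $\kappa\cdot v$ over the basic classes $\kappa$ of $X_u$. Such widths add when Laurent polynomials are multiplied, so \eqref{eq:SW} gives
\[
w(v)\ \geq\ |(nF_0+q\rho)\cdot v|+2|F_u\cdot v|\ \geq\ \frac{|nk-q|}{n}\,|\rho\cdot v| .
\]
Suppose $v^2\geq0$, $\rho\cdot v\neq0$, and $v$ is represented by a connected embedded surface of genus $h\geq1$. The adjunction inequality $2h-2\geq v^2+|\kappa\cdot v|$, see \cite{GS}, then shows that $h\geq|nk-q|/4n$.

Now consider any collection of closed connected oriented surfaces in $W_{u(k)}$, of positive genus and positive square, that spans the rational second homology. We saw that such collections exist, and that some member must have non-zero intersection with $\rho$. So the least possible value of the largest genus in such a collection tends to infinity with $k$. This number is an invariant of the oriented smooth manifold $W_{u(k)}$. Hence the $W_{u(k)}$ realize infinitely many diffeomorphism types, with or without regard to orientation.

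On the other hand the $W_{u(k)}$ are simply connected and have the same boundary and Euler characteristic. Modulo their radicals, their intersection forms therefore have the same rank and the same determinant up to sign, so only finitely many forms occur. By Boyer \cite[Corollary 0.4]{Boyer}, a given form and boundary are realized by only finitely many homeomorphism types of compact simply connected 4--manifolds. Thus infinitely many pairwise non-diffeomorphic $W_{u(k)}$ are homeomorphic. Letting $\chi(W)$ tend to infinity produces such families in infinitely many homeomorphism types.
\end{proof}

\end{document}
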